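\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tc}{\tilde{c}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\tr}{\operatorname{tr}}
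\newcommand{\re}{\operatorname{Re}}
\newcommand{\no}[1]{{:}\,#1\,{:}}
\allowdisplaybreaks

\begin{document}
\title{The Gell-Mann--Brueckner Formula for the Correlation Energy of the
Electron Gas in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the correlation energy per unit volume of the three-dimensional
electron gas, in the thermodynamic limit, equals
$c_1\rho\log\rho+c_2\rho+O(\rho^{1-c})$ at high density $\rho$, with the
constants predicted by Gell-Mann and Brueckner. This follows from matching upper
and lower bounds on the torus which are uniform in the volume, from the
mean-field regime upwards. The proof switches on the Coulomb potential one
momentum scale at a time, and uses bosonization only near the screening scale.
\end{abstract}

\tableofcontents

\section{Introduction}

The electron gas, or jellium, consists of electrons moving in a uniform
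neutralizing background. At high density $\rho$ its ground state energy per
unit volume is dominated by the kinetic and exchange energies of the free Fermi
sea, of orders $\rho^{5/3}$ and $\rho^{4/3}$. The remainder is the
\textit{correlation energy}. Second order perturbation theory gives an infinite
value for it, because it ignores screening. After work of Macke \cite{Macke} and
of Bohm and Pines \cite{BP}, Gell-Mann and Brueckner \cite{GB} summed the most
divergent terms of the perturbation series and predicted the value
$c_1\rho\log\rho+c_2\rho+o(\rho)$. Sawada, Brueckner, Fukuda and Brout
\cite{SBFB} explained the summation by treating particle--hole pairs as bosons.

\medskip

On the rigorous side, Lieb and Narnhofer \cite{LN} established the thermodynamic
limit, and Graf and Solovej \cite{GS} showed that the correlation energy is
$O(\rho^{4/3-\epsilon})$ for a small $\epsilon>0$. Sharper results were obtained
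in the \textit{mean-field regime}, where the volume is fixed and the interaction
is divided by the Fermi momentum $k_F$. Regular potentials were treated in
\cite{HPR,BNPSS1,BNPSS2,BPSS,CHN1}. For the Coulomb potential, Christiansen,
Hainzl and Nam proved the analogue of the Gell-Mann--Brueckner formula as an
upper bound in \cite{CHN2}, where they left the lower bound and the
thermodynamic limit open. They proved the mean-field lower bound in \cite{CHN3},
and extended it to couplings $k_F^{-\beta}$ with $\frac{11}{12}<\beta\le1$.
Recently Benedikter, Lill, Porta and Schlein \cite{BLPS} obtained an upper bound
in the thermodynamic limit, for the coupling $k_F^{-1}$ and potentials with
$0\le\hat V\in C_c^\infty$.

\medskip

In the present paper we prove the Gell-Mann--Brueckner formula itself: both
bounds, for the unscaled Coulomb potential, in the thermodynamic limit.

\medskip

Several tools come from earlier work. The decomposition of the Coulomb potential
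is of the type introduced by Fefferman and de la Llave \cite{FL}. Position space
estimates with particle and hole fields are used for the dilute gas in
\cite{FGHP}. The kinetic inequality of Section \ref{sec:lower} rests on
anticommutators of cubic fermionic operators, as do \cite{CHN2,CHN3} and
Hastings' sum-of-squares bounds \cite{Has}. The map from bosons to fermions in
Section \ref{sec:upper} is that of Fournais, Ruba and Solovej \cite{FRS}, for
which we need bounds polynomial in the number of bosons. The cut-off functions
used to pass between boxes go back to Robinson \cite{Rob}.

\subsection{Main Result}

We use units in which $k_F=1$. Let $\T_L=(\R/L\Z)^3$ and let $q\ge1$ be the
number of spin states. The letters $k,l$ denote momenta in
$\Z_L=\frac{2\pi}{L}\Z^3$. The letters $p,p',h,r$ denote a momentum together
with a spin, and $p-k$ has the spin of $p$. We abbreviate
$\int_k=L^{-3}\sum_k$, and likewise $\int_p$. Let $B_F=\{p:|p|\le1\}$,
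$N=|B_F|$ and
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}V(x_i-x_j),\qquad
V(x)=\int_{k\ne0}\hat V(k)e^{ik\cdot x},\qquad \hat V(k)=\frac{\alpha}{|k|^2},
\end{equation}
on $\bigwedge^NL^2(\T_L;\mathbb{C}^q)$. High density means $\alpha\to0$. The
Fermi state $\psi_\FS$ is the Slater determinant of the plane waves in $B_F$,
and $E_\FS$ is its energy. Put
\[
e_p=|p|^2-1,\qquad L_k=(B_F+k)\setminus B_F,\qquad \ve_{k,p}=e_p-e_{p-k},\qquad
\Pi(k,\omega)=\int_{p\in L_k}\frac{2\ve_{k,p}}{\ve_{k,p}^2+\omega^2}.
\]
With $F(x)=\log(1+x)-x$ we define, for even $\hat U,\hat U'\ge0$,
\begin{align}
\fr(U)&=\frac1{2\pi}\int_k\int_0^\infty F\big(\hat U(k)\Pi(k,\omega)\big)\,d\omega,\\
\fx(U,U')&=\frac12\int_k\int_{p,p'\in L_k}\delta_{\mathrm{spin}(p),\mathrm{spin}(p')}
\frac{\hat U(k)\,\hat U'(p+p'-k)}{\ve_{k,p}+\ve_{k,p'}}.
\end{align}
The form $\fx$ is symmetric, since replacing $k$ by $p+p'-k$ changes neither the
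condition $p,p'\in L_k$ nor the denominator. The bosonic and exchange
contributions are $E_{\mathrm{corr,bos}}=L^3\fr(V)$ and
$E_{\mathrm{corr,ex}}=L^3\fx(V,V)$.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Given $q$ and
$\ell_0>0$ there are $C,\alpha_0>0$ such that for all $0<\alpha\le\alpha_0$ and
all $L\ge\ell_0\alpha^{-1/2}$
\[
\big|\inf\sigma(H_N)-E_\FS-E_{\mathrm{corr,bos}}-E_{\mathrm{corr,ex}}\big|
\le CL^3\alpha^{2+c}.
\]
\end{thm}

We may thus let $L\to\infty$ at fixed $\alpha$. The density tends to
$\varrho=q/(6\pi^2)$. The result also holds for the two standard models in
$\R^3$ with the interaction $V_{\mathrm C}(x)=\alpha/(4\pi|x|)$ at density
$\varrho$. The \textit{jellium energy} $e_{\mathrm{Jel}}$ is the limit of the
ground state energy per unit volume of $N$ electrons in a Dirichlet cube of
volume $N/\varrho$ filled with a background of density $\varrho$. It exists and
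is continuous in the density \cite{LN}. The \textit{uniform electron gas energy}
$e_{\mathrm{UEG}}$ is the limit per unit volume of the least value of the kinetic
plus interaction energy minus the direct term, over grand-canonical states whose
density is $\varrho$ in a large cube and $0$ outside, except in a boundary layer
where it lies in $[0,\varrho]$. The width of the layer diverges but is small
relative to the cube \cite[Theorem 5.1]{LLS}. Csirik \cite{Cs} proved that
$e_{\mathrm{Jel}}=e_{\mathrm{UEG}}$ for all $q$, densities and couplings.

To state the constants, let
\begin{equation}\label{eq:chi}
\chi(k,y)=\frac{q}{8\pi^2k}\int_{-1}^1\frac{(1-x^2)(x+k/2)}{(x+k/2)^2+y^2}\,dx,
\qquad \chi_0(y)=\frac q{4\pi^2}\Big(1-y\arctan\frac1y\Big).
\end{equation}

\begin{thm}[Gell-Mann--Brueckner formula]\label{thm:GB}
Let $e(\alpha)$ be $e_{\mathrm{Jel}}$, $e_{\mathrm{UEG}}$, or the upper or lower
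limit of $L^{-3}\inf\sigma(H_N)$ as $L\to\infty$. Then as $\alpha\to0$
\[
e(\alpha)=\frac q{10\pi^2}-\frac{q}{32\pi^4}\,\alpha
+\frac{q^2(1-\log2)}{384\pi^6}\,\alpha^2\log\alpha
+(c_{\mathrm{bos}}+c_{\mathrm{ex}})\,\alpha^2+O(\alpha^{2+c}),
\]
where $c_{\mathrm{ex}}=\frac q{384\pi^4}\big(\frac{\log2}3-\frac{3\zeta(3)}{2\pi^2}\big)$ and
\[
c_{\mathrm{bos}}=\frac1{8\pi^3}\int_0^\infty\chi_0^2\Big(\log\chi_0-\frac12\Big)dy
-\frac1{4\pi^3}\int_0^\infty\!\!\int_0^\infty
\big(\chi(k,y)^2-1_{k\le1}\,\chi_0(y)^2\big)\,dy\,\frac{dk}k.
\]
\end{thm}

We comment on these results.

\medskip

\textbf{1.} In Rydberg units the interaction is $2/|x|$, and the energy per unit
volume at density $\rho=qk_F^3/(6\pi^2)$ is $k_F^5\,e(8\pi/k_F)$. The correlation
energy therefore has the form $c_1\rho\log\rho+c_2\rho+O(\rho^{1-c/3})$. For
$q=2$ and per particle it is
$\frac{2(1-\log2)}{\pi^2}\log r_s+\mathrm{const}+O(r_s^c)$, where $r_s$ is the
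Wigner--Seitz radius. This is the formula of \cite{GB}.

\medskip

\textbf{2.} Take $L=2\pi k_F$ and $\alpha=gk_F^{-1-\beta}$. Then $k_F^2H_N$ is
the Hamiltonian on $\T_{2\pi}$ with potential $k_F^{-\beta}g|k|^{-2}$, and for
$q=1$ the two contributions become those of \cite{CHN2,CHN3}. Theorem
\ref{thm:main} gives both bounds for every $-1<\beta\le1$, with error
$O(k_F^{3-2\beta-c(1+\beta)})$. This is the whole range from the mean-field
scaling to the end of the high density regime. Previously the upper bound was
known for $\beta=1$ and the lower bound for $\beta>\frac{11}{12}$. At $\beta=1$
the papers \cite{CHN2,CHN3} have smaller errors and allow more potentials.

\medskip

\textbf{3.} The exponent $c$ is small and we do not optimize it. In particular
we do not reach the next predicted term, of order $\alpha^3\log\alpha$ \cite{CM}.
The preprint \cite{Cs} is used only to pass from our lower bound on
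$e_{\mathrm{Jel}}$ and our upper bound on $e_{\mathrm{UEG}}$ to the two opposite
bounds.

\subsection{Overview of the Proof}

\subsubsection*{Rewriting the Hamiltonian}

Let $c_p$ be the annihilation operators of the plane waves. Put $\tc_p=c_p$ for
$p\notin B_F$ and $\tc_p=c_p^*$ for $p\in B_F$, so that $\tc_p\psi_\FS=0$. Normal
ordering $\no{\cdot}$ always refers to $\psi_\FS$. Define
\[
T=\sum_p|e_p|\,\tc_p^*\tc_p,\qquad\cN=\sum_p\tc_p^*\tc_p,\qquad
\rho_k=\sum_pc_{p-k}^*c_p=\dG(e^{-ik\cdot x}).
\]
For a potential $U$ let $W(U)$ be $\sum_{i<j}U(x_i-x_j)$ minus its expectation
in $\psi_\FS$. On the $N$-particle space $H_N=E_\FS+T+W(V)$, and
\begin{equation}\label{eq:Wpos}
W(U)=\frac12\int_{k\ne0}\hat U(k)\big(\rho_k^*\rho_k-|L_k|\big).
\end{equation}
Introduce for each spin the particle and hole fields
\[
u(x)=L^{-3/2}\sum_{p\notin B_F}e^{ip\cdot x}\tc_p,\qquad
v(x)=L^{-3/2}\sum_{h\in B_F}e^{-ih\cdot x}\tc_h,
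\]
and set $B=vu$ and $D=u^*u-v^*v$, summed over spin. The density is
$N/L^3+D+B+B^*$, so Wick's theorem gives
\begin{align}
W(U)&=\iint U(x-y)\Big(\re B(x)B(y)+B^*(x)B(y)+2\re D(x)B(y)
+\tfrac12\no{D(x)D(y)}\Big)dx\,dy\nonumber\\
&\quad-\sum_p\Sigma(p)\big(c_p^*c_p-1_{B_F}(p)\big),\qquad
\Sigma(p)=\int_k\hat U(k)1_{B_F}(p-k).\label{eq:Wick}
\end{align}
The double integral equals $\frac12\int_k\hat U(k)\no{\rho_k^*\rho_k}$.

\subsubsection*{Decomposition into Scales}

Let $f\ge0$ be smooth, radial and supported in $|k|\le\frac12$. Normalize it so
that the radial function $\phi_0=f*f$ has $\int_0^\infty x\phi_0(x)dx=1$. Set
\[
\hat U_s(k)=\alpha s^{-2}\phi_0(|k|/s),\qquad\text{so that}\qquad
\hat V(k)=\int_0^\infty\hat U_s(k)\frac{ds}s\quad(k\ne0).
\]
Then $\hat U_s\ge0$ is supported in $|k|\le s$. Also $U_s\ge0$, as it is the
periodization of a rescaled copy of $|\check f|^2$. For $s\ge\sqrt\alpha$,
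\begin{equation}\label{eq:Us}
\|U_s\|_1\le C\alpha s^{-2},\qquad U_s(0)\le C\alpha s,\qquad
\int_k\hat U_s^2\le C\alpha^2s^{-1}.
\end{equation}
Fix $m\in\{0,\alpha^2\}$ and define
\[
\hat V_s(k)=\int_m^s\hat U_{s'}(k)\frac{ds'}{s'}\quad(k\ne0),\qquad
\hat V_s(0)=0,\qquad\cE(s)=L^{-3}\inf\sigma\big(T+W(V_s)\big).
\]
We will prove, for both values of $m$, that
\begin{equation}\label{eq:goal}
|\cE(\infty)-\fr(V)-\fx(V,V)|\le C\alpha^{2+c}.
\end{equation}
The case $m=0$ is Theorem \ref{thm:main}. The other case is needed only to change
the boundary conditions. We use the scales
\[
\mu=\sqrt\alpha,\qquad M=\alpha^{-\epsilon},\qquad K=M\mu,\qquad
\Lambda=\alpha^{-\delta},
\]
where $0<\delta\le\epsilon\le\frac1{10}$ are absolute constants chosen at the
end. Screening takes place at momenta of order $\mu$. Let $\cH^\Lambda$ be the
subspace in which all particles have momentum at most $3\Lambda$, and let
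$\cE^\Lambda(s)$ be defined as $\cE(s)$ with the quadratic form restricted to
$\cH^\Lambda$.

Throughout, $L\ge\ell_0/\mu$, $\alpha$ is small, and no constant depends on $L$.
In $M^C$ and $\Lambda^C$ the exponent is absolute and may change from line to
line. We write $X\lesssim Y$, or $X=\tO(Y)$, if for each $\eta>0$ we have
$|X|\le C_\eta\alpha^{-\eta}Y$ for all sufficiently small $\alpha$. On $\T_L$,
$|x|$ is the distance to $0$, and $\langle x\rangle=(1+x^2)^{1/2}$. We fix a
smooth $z:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

\subsubsection*{Outline of the Paper}

In Section \ref{sec:apriori} we show that $T\lesssim\alpha^2L^3$ in all ground
states. In Section \ref{sec:large} we compute $\cE'(s)$ for $s\ge K$. For this we
use only that a commutator with the Hamiltonian has zero expectation in an
eigenstate, so no trial state is needed, and the exchange contribution appears
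here. It then remains to determine $\cE(K)$. Section \ref{sec:lower} bounds it
from below by a kinetic inequality and the uncertainty principle. Section
\ref{sec:upper} bounds it from above by a product state over boxes, and concludes
Theorem \ref{thm:main}. Theorem \ref{thm:GB} is proved in Section \ref{sec:TL}.

\section{A Priori Estimates}\label{sec:apriori}

Let $\Psi$ be a normalized $N$-particle eigenvector of the total momentum with
finite kinetic energy. Expectations $\langle\cdot\rangle$ in $\Psi$ are
translation invariant. All ground states below are chosen of this form. We write
\[
t=L^{-3}\langle T\rangle,\qquad w(U)=L^{-3}\langle W(U)\rangle,\qquad
Q_2(s)=\re\langle(U_s*B)(0)B(0)\rangle.
\]
In this section we prove the following:

\begin{thm}\label{thm:apriori}
Suppose that $t+w(V_S)\le0$ for some $S\in[K,\infty]$. Then $t\lesssim\alpha^2$,
and for all $s\ge K$
\[
|Q_2(s)|\lesssim\alpha^2\min\{1,s^{-1/2}\},\qquad
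w(U_s)\ge Q_2(s)-\tO\big(\alpha^2(\alpha/s^2)^{1/4}\big).
\]
If $\Psi\in\cH^\Lambda$, then also
$w(U_s)\le Q_2(s)+\tO\big(\Lambda^3\alpha^2(\alpha/s^2)^{1/4}\big)$.
\end{thm}

The hypothesis holds for the ground states defining $\cE(S)$ and
$\cE^\Lambda(S)$, by comparison with $\psi_\FS$.

\subsection{Lattice Estimates}

Comparing lattice points with volumes, we see that the number of $p$ with
$|e_p|\le E$ is at most $CL^3(E+L^{-1})$ for $E\le3$. Hence
$|L_k|\le CL^3\min\{|k|,1\}$. Moreover
\begin{equation}\label{eq:shell}
L^{-3}\#\{p:|e_p|\le E\}\lesssim E\qquad(\alpha\le E\le3).
\end{equation}
This is clear if $E\ge1/L$. Otherwise $L\le1/\alpha$, and the shell meets at most
$C(EL^2+1)\le CEL^2$ spheres $|p|^2=(2\pi/L)^2n$. Each contains at most
$C_\eta L^{1+\eta}$ points, by the divisor bound for sums of two squares.

We also use the following estimate from \cite{CHN1}, recalled in
\cite[Section 3]{CHN2} and rescaled here to our units:
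\begin{equation}\label{eq:lune}
\int_{p\in L_k}\ve_{k,p}^{-1}\le C\min\{1,|k|^{-2}\}.
\end{equation}
In particular $\Pi(k,\omega)\le C\min\{1,|k|^{-2}\}$, while
$\int_0^\infty\Pi(k,\omega)d\omega=\pi|L_k|/L^3$.

Finally, let $\varphi$ be smooth on $\R^3$ with
$|\partial^\beta\varphi|\le A\lambda^{-|\beta|}$ for $|\beta|\le n$, and let
$\check\varphi(x)=\int_k\varphi(k)e^{ik\cdot x}$. Then
\begin{equation}\label{eq:decay}
\|\langle\lambda|x|\rangle^n\check\varphi\|_2^2\le C_nA^2L^{-3}\,
\#\{k:\operatorname{dist}(k,\operatorname{supp}\varphi)\le2\pi n/L\}.
\end{equation}
This is Parseval's identity, because multiplication by
$\frac L{2\pi}(e^{2\pi ix_j/L}-1)$, whose modulus is comparable to $|x_j|$, acts
on $\varphi$ as a difference quotient.

\subsection{Products of Two Annihilation Operators}

Put $\theta=(t+\alpha^2)^{1/2}$. Splitting at $|e_p|=\alpha$ and using
\eqref{eq:shell} gives
\begin{equation}\label{eq:number}
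L^{-3}\langle\cN\rangle\lesssim\theta^2/\alpha.
\end{equation}
A product of two annihilation operators obeys a much better bound.

\begin{lem}\label{lem:pair}
Let $a=L^{-3/2}\sum_p\varphi(p)\tc_p$ and $a'=L^{-3/2}\sum_p\varphi'(p)\tc_p$,
where $|\varphi|,|\varphi'|\le1$. If $\varphi'$ is supported in $|p|\le P$ with
$P\ge2$, then $\|a'a\Psi\|\lesssim P^{3/2}\theta$.
\end{lem}

\pf We may assume that $\varphi$ and $\varphi'$ each involve a single spin. Let
$a_0$ be the part of $a$ with $|e_p|\le\alpha$. For $j\ge1$ let $a_j$ be the part
with $2^{j-1}\alpha<|e_p|\le\min\{2^j\alpha,3\}$, and let $a_\infty$ be the part
with $|p|>2$. Decompose $a'$ likewise. Then
\[
a'a=\sum_ja'_{\le j}a_j-\sum_ja_{<j}a'_j,
\]
with $O(|\log\alpha|)$ terms. By \eqref{eq:shell} the operator norms of
$a_{\le j}$ and $a'_{\le j}$ are $\lesssim(2^j\alpha)^{1/2}$. For $j\ge1$,
translation invariance gives
$\|a_j\Psi\|^2,\|a_j'\Psi\|^2\le2t/(2^j\alpha)$. So each term with
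$1\le j<\infty$ contributes $\tO(\sqrt t)$, and $j=0$ contributes $\tO(\alpha)$.
For $j=\infty$ use $\|a_\infty\Psi\|^2,\|a'_\infty\Psi\|^2\le t$ together with
$\|a'\|\le CP^{3/2}$ and $\|a_{<\infty}\|\le C$. \epf

In particular $\|B(x)\Psi\|\lesssim\theta$. For a pair operator
$b=\sum_{h\in B_F,\,p\notin B_F}A(h,p)\tc_h\tc_p$ the anticommutation relations
give
\begin{equation}\label{eq:comm}
[b,b^*]\le\|A\|_\HS^2,\qquad\text{so}\qquad\|b^*\Psi\|\le\|b\Psi\|+\|A\|_\HS.
\end{equation}

\subsection{The Interaction at One Scale}

Let $Q_4(s)=\frac12\int U_s(x)\|u(0)u(x)\Psi\|^2dx$, summed over spins. It is
non-negative because $U_s\ge0$.

\begin{prop}\label{prop:scale}
For $s\ge\sqrt\alpha$ it holds that
\begin{align*}
|Q_2(s)|&\lesssim\alpha s^{-2}\theta^2+\alpha\min\{1,s^{-1/2}\}\theta,\\
|w(U_s)-Q_2(s)-Q_4(s)|&\le\tfrac12Q_4(s)+\tO\big((\alpha/s^2)^{1/4}\theta^2\big).
\end{align*}
\end{prop}

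\pf We have $|Q_2|\le\|(U_s*B)(0)^*\Psi\|\,\|B(0)\Psi\|$. The kernel of
$(U_s*B)(0)$ has squared Hilbert--Schmidt norm
$\int_k\hat U_s^2|L_k|/L^3\le C\alpha^2\min\{1,s^{-1}\}$. The first bound now
follows from \eqref{eq:comm}, \eqref{eq:Us} and Lemma \ref{lem:pair}.

For the second we go through \eqref{eq:Wick}, dividing by $L^3$. The term
$B^*B$, and all terms of $\no{DD}$ except the one giving $Q_4$, have a product
$vu$ or $vv$ on the right and the adjoint of one on the left. By Lemma
\ref{lem:pair} they are $\tO(\alpha s^{-2}\theta^2)$.

Since $\hat U_s\ge0$, we may apply the Cauchy--Schwarz inequality to the term
$DB$. The Fourier components of $D$ obey $D_k^*D_k\le\no{D_k^*D_k}+\cN$. Hence
this term is at most
\[
2\Big(2Q_4+\tO(\alpha s^{-2}\theta^2)+U_s(0)L^{-3}\langle\cN\rangle\Big)^{1/2}
\,\tO(\alpha s^{-2}\theta^2)^{1/2}
\le\tfrac12Q_4+\tO\big((\alpha s^{-2}+\alpha^{1/2}s^{-1/2})\theta^2\big),
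\]
where we used \eqref{eq:Us} and \eqref{eq:number}.

In the last term of \eqref{eq:Wick} we may subtract any constant from $\Sigma$,
as the particle number is $N$. Let $\bar\Sigma$ be the integral of which $\Sigma$
is a Riemann sum. It is radial, with
$|\nabla\bar\Sigma|\le C\alpha\min\{1,s^{-3}\}$. The cells inside the unit ball
and those meeting its boundary each contribute at most
$C\alpha\min\{1,s^{-2}\}/L$ to $|\Sigma-\bar\Sigma|$. Thus, with $\Sigma_*$ the
value of $\bar\Sigma$ on the unit sphere,
\[
|\Sigma(p)-\Sigma_*|\le C\alpha\min\{1,s^{-2}\}\,(|e_p|+L^{-1}).
\]
By \eqref{eq:number} and $L^{-1}\le C\sqrt\alpha$ the last term is
$\tO(\alpha^{1/2}\min\{1,s^{-2}\}\theta^2)$. All these errors are
$\tO((\alpha/s^2)^{1/4}\theta^2)$. \epf

\noindent\textbf{Proof of Theorem \ref{thm:apriori}:} Let $0<\eta<\epsilon$ and
$K_1=\alpha^{1/2-\eta}$. By \eqref{eq:Wpos},
\[
w(V_{K_1})\ge-C\int_{0<|k|\le K_1}\alpha|k|^{-1}\ge-C\alpha^{2-2\eta}.
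\]
We integrate Proposition \ref{prop:scale} over $s\in[K_1,S]$ against $ds/s$ and
drop $Q_4$. This gives
\[
t\le-w(V_S)\le C\alpha^{2-2\eta}
+C_\eta\alpha^{-\eta/4}\big(\alpha^{\eta/2}\theta^2+\alpha\theta\big).
\]
Hence $\theta^2\le C_\eta\alpha^{2-2\eta}$ for small $\alpha$, that is,
$\theta\lesssim\alpha$. The other claims follow from Proposition
\ref{prop:scale}, since on $\cH^\Lambda$ Lemma \ref{lem:pair} gives
$Q_4(s)\lesssim\Lambda^3\alpha s^{-2}\theta^2$. \epf

\section{Analysis of the Momenta Above the Screening Scale}\label{sec:large}

In this section we reduce the problem to the potential $V_K$.

\begin{thm}\label{thm:large}
Let $\mathcal R=\alpha^2(\Lambda^{-1/2}+\Lambda^CM^{-1/2})$. Then
\[
\cE(K)-\fr(V_K)-\tO(\mathcal R)\le\cE(\infty)-\fr(V)-\fx(V,V)
\le\cE^\Lambda(K)-\fr(V_K)+\tO(\mathcal R).
\]
\end{thm}

We will use the bilinear form of second order perturbation theory,
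\begin{equation}\label{eq:second}
\mathfrak e(U,U')=-\frac12\int_k\hat U'(k)\int_{p,p'\in L_k}
\frac{\hat U(k)-\delta_{\mathrm{spin}(p),\mathrm{spin}(p')}\hat U(p+p'-k)}
{\ve_{k,p}+\ve_{k,p'}}
=\fx(U,U')-\frac1{4\pi}\int_k\hat U\hat U'\int_0^\infty\Pi^2d\omega.
\end{equation}

\subsection{The Stationarity Argument}

\begin{prop}\label{prop:stat}
Let $K\le s\le\Lambda$ and let $\Psi$ be a ground state for $\cE(s)$ or for
$\cE^\Lambda(s)$. Then
\[
|Q_2(s)-2\mathfrak e(U_s,V_s)|\lesssim\alpha^2\Lambda^{-1/2}+\Lambda^C\alpha^3s^{-2}.
\]
\end{prop}

\pf Write $U=U_s$, $W=W(V_s)$, $\bar s=\min\{s,1\}$ and $\sigma=\bar s/\Lambda$.
Let
\[
\zeta(p)=z(|e_p|/\sigma)\Big(1-z\Big(\frac{|e_p|}{s(2+s)}\Big)\Big).
\]
The second factor equals $1$ at $p$ and at $p-k$ whenever $p\in L_k$ and
$|k|\le s$. Let $u_\tau,v_\tau$ be the fields $u,v$ with the multiplier
$\zeta(p)e^{-\tau|e_p|}$ inserted, and let $B_\tau=v_\tau u_\tau$. Define
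\[
\mathcal B_\tau=\frac12\iint U(x-y)B_\tau(x)B_\tau(y)\,dx\,dy,\qquad
A=\int_0^\infty\mathcal B_\tau\,d\tau.
\]
Then $[T,A]=-\mathcal B_0$. Both $A$ and $A^*$ conserve the particle number and
preserve $\cH^\Lambda$. In either case therefore $\langle[T+W,A]\rangle=0$, that
is,
\begin{equation}\label{eq:stat}
\langle\mathcal B_0\rangle=\langle[W,A]\rangle.
\end{equation}

\textit{Step 1: Removing the cut-off.} By \eqref{eq:shell}, for $|k|\le s$ only
$\tO(\sigma)L^3$ points $p\in L_k$ have $\zeta(p)\zeta(p-k)\ne1$. Put $B'=B-B_0$.
These pair operators commute, so
\[
Q_2(s)-2L^{-3}\re\langle\mathcal B_0\rangle=\re\langle(U*B')(0)\,(B+B_0)(0)\rangle.
\]
By \eqref{eq:comm}, Lemma \ref{lem:pair} and Theorem \ref{thm:apriori} this is
\[
\tO\Big(\alpha\big(\alpha^2s^{-2}+(\alpha^2s^{-1}\sigma)^{1/2}\big)\Big)
=\tO\big(\alpha^3s^{-2}+\alpha^2\Lambda^{-1/2}\big).
\]
Next, $\langle[W,A]\rangle_\FS=-\langle AW\rangle_\FS$, and only the term
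$B^*B^*$ of \eqref{eq:Wick} contributes to it. There are two direct and two
exchange contractions. They show that $L^{-3}\langle[W,A]\rangle_\FS$ is the
first expression in \eqref{eq:second} for $\mathfrak e(U,V_s)$, with the factor
$\zeta(p)\zeta(p-k)\zeta(p')\zeta(p'-k)$ inserted. By \eqref{eq:lune}, removing
this factor costs
$\tO\big(\sigma\|\hat U\|_\infty\int_k\hat V_s\big)=\tO(\alpha^2/\Lambda)$.

In view of \eqref{eq:stat} it remains to prove that
\begin{equation}\label{eq:WA}
L^{-3}\big|\langle[W,A]\rangle-\langle[W,A]\rangle_\FS\big|
\lesssim\Lambda^C\alpha^3s^{-2}.
\end{equation}

\textit{Step 2: Monomials.} Fix $x,y,\tau$ and the spins, and let
$X=v_\tau(x)u_\tau(x)v_\tau(y)u_\tau(y)=X_1X_2X_3X_4$. Each $X_i$ creates or
annihilates a fermion in some function $f_i$, and $X_i\psi_\FS=0$. The
multipliers have derivatives of order $n$ bounded by
$C_n(\Lambda/\sigma)^ne^{-\tau\sigma/2}$. They are supported in a set of measure
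at most $C\Lambda^3\bar s$. So \eqref{eq:decay} and Theorem \ref{thm:apriori}
give
\begin{equation}\label{eq:fi}
\|f_i\|\le\Lambda^C\bar s^{1/2},\qquad
\|\langle\bar s|\cdot-x|\rangle^3f_i\|\le\Lambda^C\bar s^{1/2}\Theta,\qquad
\|X_i\Psi\|\le(t/\sigma)^{1/2}\lesssim\Lambda^C\alpha\bar s^{-1/2},
\end{equation}
where $\Theta=\langle\bar s|x-y|\rangle^3e^{-\tau\sigma/2}$.

Suppose that $X'$ is obtained from $X$ by changing at most two of the functions
$f_i$, and expand it by Wick's theorem. Two unchanged factors have zero
contraction. Hence every term which is not fully contracted contains an unchanged
factor, which can be moved to the right to act on $\Psi$. We bound the other
factors and the contractions by the norms of their functions. If one $f_i$ is
replaced by $f'$, there is no full contraction, and
\begin{equation}\label{eq:one}
X'\psi_\FS=0,\qquad\|X'\Psi\|\lesssim\Lambda^C\alpha\bar s^{1/2}\|f'\|.
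\end{equation}
If at most two $f_i$ are multiplied by functions of modulus one, then
\begin{equation}\label{eq:two}
|\langle X'\rangle-\langle X'\rangle_\FS|\lesssim\Lambda^C\alpha\bar s\,\Theta.
\end{equation}

\textit{Step 3: The commutator.} Let
$\phi(\xi)=\int_k\hat V_s(k)e^{ik\cdot\xi}\rho_k$ be the electric potential. Let
$\kappa_\xi$ be the translate to $\xi$ of the function on $\T_L$ with Fourier
coefficients $1-z(|k|/s)$. These equal $1$ on the support of $\hat V_s$, so
\eqref{eq:Wpos} gives
\begin{equation}\label{eq:WX}
[W,X]=\int\big(\phi(\xi)-\phi(x)\big)[\dG(\kappa_\xi),X]\,d\xi
-\frac12\int_k\hat V_s(k)[\rho_k^*,[\rho_k,X]].
\end{equation}
We could subtract $\phi(x)$ because $\int\kappa_\xi d\xi=1$ and $X$ conserves the
particle number. Only the electric field therefore enters. Since $w(V_s)\le0$ and
$|k|^2\hat V_s\le\alpha$,
\[
\langle|\nabla\phi|^2\rangle=L^{-3}\int_k|k|^2\hat V_s^2\langle\rho_k^*\rho_k\rangle
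\le\alpha\int_k\hat V_s\frac{|L_k|}{L^3}\le C\alpha^2s^2.
\]
Thus $\|(\phi(\xi)-\phi(x))\Psi\|\le C\alpha s|\xi-x|$. The commutator
$[\dG(\kappa_\xi),X]$ is a sum of four monomials, in which one $f_i$ is replaced
by $\pm\kappa_\xi f_i$. By the Cauchy--Schwarz inequality, \eqref{eq:decay} for
$\kappa_\xi$, and \eqref{eq:fi},
\[
\int|\xi-x|\,\|\kappa_\xi f_i\|\,d\xi
\le C\bar s^{-5/2}\Big(\int\langle\bar s|\xi-x|\rangle^6\|\kappa_\xi f_i\|^2d\xi\Big)^{1/2}
\le C\bar s^{-5/2}s^{3/2}\Lambda^C\bar s^{1/2}\Theta\le\Lambda^C\bar s^{-1/2}\Theta.
\]
By \eqref{eq:one} the first term of \eqref{eq:WX} has expectation
$\tO(\Lambda^C\alpha^2s\Theta)$ in $\Psi$, and zero in $\psi_\FS$. The double
commutator is a sum of sixteen monomials covered by \eqref{eq:two}, and
$\int_k\hat V_s\le C\alpha s$. Altogether
\[
|\langle[W,X]\rangle-\langle[W,X]\rangle_\FS|\lesssim\Lambda^C\alpha^2s\,\Theta.
\]
Finally $\int_0^\infty\!\int U(x-y)\Theta\,dy\,d\tau\le C\alpha s^{-2}\sigma^{-1}$
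and $s/\sigma\le\Lambda^2$. This proves \eqref{eq:WA}. \epf

\subsection{Integration over the Scales}

\noindent\textbf{Proof of Theorem \ref{thm:large}:} Put
$\mathfrak f(U)=\fr(U)+\fx(U,U)$. As $F'(x)+x=x^2/(1+x)$, we get from
\eqref{eq:second} and \eqref{eq:lune} that for $s\ge K$
\begin{equation}\label{eq:fprime}
\Big|s\frac d{ds}\mathfrak f(V_s)-2\mathfrak e(U_s,V_s)\Big|
\le C\alpha s^{-2}\int_{k\ne0}\hat V\min\{1,\hat V\}\min\{|k|,1\}
\lesssim\alpha^3s^{-2}.
\end{equation}
Integrating first over $p$ and then over $p'$, we also find
\begin{equation}\label{eq:xbound}
\fx(U,U')\le C\int_{k\ne0}\hat U(k)\min\{1,|k|^{-2}\}\;
\sup_{a}\int_{l\ne0,\,|l-a|\le1}\hat U'(l).
\end{equation}
In particular $\fx(V_K,V_K)\le C\alpha^2K^2$. Moreover
\[
0\le\hat V-\hat V_\Lambda\le C\alpha\min\{\Lambda^{-2},|k|^{-2}\}+\hat V1_{|k|\le m}.
\]
With \eqref{eq:xbound} and $|F'(x)|\le\min\{1,x\}$ this gives
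$|\mathfrak f(V)-\mathfrak f(V_\Lambda)|\le C\alpha^2/\Lambda$.

The functions $\cE$ and $\cE^\Lambda$ are Lipschitz on $[K,\Lambda]$, since
$W(U_s)$ is bounded. Where they are differentiable, the derivative is $w(U_s)/s$
in a corresponding ground state. We insert Theorem \ref{thm:apriori}, Proposition
\ref{prop:stat} and \eqref{eq:fprime}, and use $\alpha/s^2\le M^{-2}$. The result
is
\[
\cE(\Lambda)-\cE(K)\ge\mathfrak f(V_\Lambda)-\mathfrak f(V_K)-\tO(\mathcal R),\qquad
\cE^\Lambda(\Lambda)-\cE^\Lambda(K)\le\mathfrak f(V_\Lambda)-\mathfrak f(V_K)+\tO(\mathcal R).
\]
For the remaining scales we use
$w(V_\infty)=w(V_\Lambda)+\int_\Lambda^\infty w(U_s)ds/s$ and Theorem
\ref{thm:apriori}. In a ground state for $\cE(\infty)$ this yields
$\cE(\infty)\ge\cE(\Lambda)-\tO(\mathcal R)$. In a ground state for
$\cE^\Lambda(\Lambda)$ it yields
$\cE(\infty)\le\cE^\Lambda(\Lambda)+\tO(\mathcal R)$. \epf

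\section{The Lower Bound at the Screening Scale}\label{sec:lower}

In this section we prove the following:

\begin{thm}\label{thm:lower}
If $\epsilon$ is small enough, then $\cE(K)\ge\fr(V_K)-\tO(\alpha^2/M)$.
\end{thm}

In this section and the next we use the parameters
\[
\sigma=\mu M^{-2},\qquad\gamma=M^{-3},\qquad\kappa=\gamma\sigma,\qquad
n_*=\sigma M^{-6}.
\]
Pairs closer than about $\sigma$ to the Fermi surface will be discarded. The rest
are sorted by energy into $O(M^6)$ bins of width $\kappa$, and bins of density
less than $n_*$ are discarded too.

\subsection{Stability of the Bosonic Energy}

For $x\ge0$ and a measure $\nu$ on $(0,\infty)$ with mass $|\nu|$, let
\[
\fg(x,\nu)=\frac1{2\pi}\int_0^\infty
F\Big(x\int\frac{2\ve}{\ve^2+\omega^2}\,d\nu(\ve)\Big)d\omega.
\]
Then $\fr(V_K)=\int_k\fg(\hat V_K(k),\nu_k)$ with
$\nu_k=\int_{p\in L_k}\delta_{\ve_{k,p}}$. For $|k|\le K$ we have
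$|\nu_k|\le CK$, and $\nu_k$ is supported in $(0,3|k|]$.

The kernel $2\ve/(\ve^2+\omega^2)$ has integral $\pi$ over $\omega>0$, and its
logarithmic derivative in $\ve$ is at most $1/\ve$ in modulus. Since
$-1\le F'\le0$, we obtain three properties:
\begin{itemize}
\item[(a)] $-|\nu|/2\le\partial_x\fg\le0$.
\item[(b)] Removing a mass $n$ from $\nu$ changes $\fg$ by at most $xn/2$.
\item[(c)] Multiplying the points of $\nu$ by factors $1+O(\gamma)$ changes $\fg$
by $O(\gamma x|\nu|)$.
\end{itemize}
We have $\gamma K=\sigma$ and $\sigma\int_k\hat V_K\le C\sigma\alpha K=C\alpha^2/M$.
So removing a mass $\tO(\sigma)$ from each $\nu_k$, and then moving its points as
in (c), changes $\fr(V_K)$ by $\tO(\alpha^2/M)$.

\subsection{The Kinetic Inequality}

Let $0\le\vartheta\le1$ be smooth and supported in $(0,1)$, equal to $1$ on
$[\gamma,1-\gamma]$, with $|\vartheta^{(n)}|\le C_n\gamma^{-n}$. Fix an offset
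$y\in[0,1)$. For the integers $j$ with $\lambda_j:=\kappa(j+y)\in[\sigma,3K]$
define
\begin{align*}
a_j(p,h)&=\vartheta\Big(\frac{e_p-e_h-\lambda_j}\kappa\Big)z(e_p/\sigma)\,z(-e_h/\sigma),
\qquad n_j(k)=\int_ha_j(h+k,h)^2,\\
g_j(p,h)&=\frac{\lambda_j^{1/2}\,a_j(p,h)}{(n_j(p-h)+\gamma n_*)^{1/2}}
\big(1-z(|p-h|/K)\big),\qquad
b_{k,j}=L^{-3/2}\sum_hg_j(h+k,h)\,c_h^*c_{h+k}.
\end{align*}
As kernels, $a_j$ and $g_j$ are diagonal in spin. The function $n_j$ is smooth
and even on $\R^3$. The $g_j$ have disjoint supports, contained in
\[
\sigma\le e_p\le4K,\qquad\sigma\le-e_h\le4K,\qquad|p-h|\le2K,
\]
and $|\partial^\beta g_j|\le M^C\mu^{-|\beta|}$ for $|\beta|\le4$.

\begin{prop}\label{prop:kin}
It holds that $\mathcal S:=\sum_{k,j}b_{k,j}^*b_{k,j}\le(1+M^C\alpha)\,T$.
\end{prop}

\pf For $i=(j,x)$ put
\[
b_i=L^{-3/2}\sum_ke^{ik\cdot x}b_{k,j}=\sum_{h,p}A_i(h,p)\,\tc_h\tc_p=\dG(A_i),\qquad
A_i(h,p)=L^{-3}e^{i(p-h)\cdot x}g_j(p,h).
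\]
With $\int_i=\sum_j\int dx$ we have $\mathcal S=\int_ib_i^*b_i$. Let $\omega_x$ be
multiplication by $\langle\mu|\cdot-x|\rangle^4$. Applying \eqref{eq:decay} in one
momentum variable and summing over the other gives
$\|A_i\omega_x\|_\HS^2+\|\omega_xA_i\|_\HS^2\le M^C\mu^4$. The norm of $\dG(X)$ is
at most the trace norm of $X$. So for $i'=(j',x')$
\[
\|[b_{i'},b_i^*]\|\le\|A_{i'}A_i^*\|_1+\|A_i^*A_{i'}\|_1
\le M^C\mu^4\|\omega_x^{-1}\omega_{x'}^{-1}\|_\infty
\le M^C\mu^4\langle\mu|x-x'|\rangle^{-4}.
\]
Hence
\begin{equation}\label{eq:schur}
\sup_i\int_{i'}\|[b_{i'},b_i^*]\|\le M^C\mu.
\end{equation}

Extend the kernels antisymmetrically, $A_i(p,h)=-A_i(h,p)$, and define
\[
d_{i,r}=\sum_{r'}\frac{A_i(r',r)}{|e_r|+|e_{r'}|}\,\tc_{r'},\qquad
Z_r=\int_id_{i,r}^*b_i.
\]
Then $b_i=\sum_r|e_r|d_{i,r}\tc_r$, so $\mathcal S=\sum_r|e_r|Z_r^*\tc_r$. In any
state therefore
\begin{equation}\label{eq:CS}
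\langle\mathcal S\rangle^2\le\langle T\rangle\sum_r|e_r|\langle Z_r^*Z_r\rangle.
\end{equation}
The $d$'s commute with the $b$'s, and this gives the identity
\[
Z_r^*Z_r+Z_rZ_r^*=\int_i\int_{i'}\{d_{i,r},d_{i',r}^*\}\,b_i^*b_{i'}
+\int_i\int_{i'}d_{i',r}^*[b_{i'},b_i^*]\,d_{i,r}.
\]
We drop $Z_rZ_r^*\ge0$, multiply by $|e_r|$ and sum over $r$. Since the $g_j$ have
disjoint supports, the first term on the right becomes
\[
\sum_{k,j}\Big(\int_h\frac{g_j(h+k,h)^2}{e_{h+k}-e_h}\Big)b_{k,j}^*b_{k,j}\le\mathcal S,
\]
because $\lambda_j\le e_{h+k}-e_h$ on the support of $g_j$. By \eqref{eq:schur}
and the Schur test, the second term is at most
$M^C\mu\sum_r|e_r|\int_id_{i,r}^*d_{i,r}$. The integration over $x$ makes this
diagonal in $r'$. For each $r'$ at most $CK^3L^3$ values of $r$ contribute, and
$|e_r|(|e_r|+|e_{r'}|)^{-2}\le\sigma^{-2}|e_{r'}|$. The second term is thus at
most $M^C\mu K^3\sigma^{-2}T\le M^C\alpha T$. Now \eqref{eq:CS} reads
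$\langle\mathcal S\rangle^2\le\langle T\rangle(\langle\mathcal S\rangle+M^C\alpha\langle T\rangle)$,
which implies the claim. \epf

\subsection{The Uncertainty Principle}

\noindent\textbf{Proof of Theorem \ref{thm:lower}:} Let $\Psi$ be a ground state
for $\cE(K)$. By \eqref{eq:Wpos}, $t\le CM^2\alpha^2$. For $0<|k|\le K$ call $j$
\textit{good} if $n_j(k)\ge n_*$. For such $j$ let
\[
\beta_{k,j}=(L^3n_j(k))^{-1/2}\sum_ha_j(h+k,h)\,c_h^*c_{h+k}.
\]
Then $\lambda_j\beta_{k,j}^*\beta_{k,j}\le(1+\gamma)b_{k,j}^*b_{k,j}$. For small
$\epsilon$, Proposition \ref{prop:kin} gives
\begin{equation}\label{eq:kin2}
\int_k\sum_{j\text{ good}}\lambda_j\langle\beta_{k,j}^*\beta_{k,j}\rangle
\le(1+2\gamma)t\le t+C\alpha^2/M.
\end{equation}

Fix $k$ and put $x=\hat V_K(k)$. Sums over $j$ now run over the good indices. If
there is one, then $|k|\ge\sigma/2$ and so $x\le M^C$. Let $(X_a)$ be the list of
operators
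\[
\lambda_j^{1/2}\beta_{k,j},\qquad\lambda_j^{1/2}\beta_{-k,j}^*,\qquad(x/L^3)^{1/2}\rho_k.
\]
The matrix $\mathsf M_{ab}=\langle[X_b,X_a^*]\rangle$ is the difference of two
positive matrices, namely $\langle X_bX_a^*\rangle$ and $\langle X_a^*X_b\rangle$.
Hence $\|\mathsf M\|_1\le\sum_a\langle\{X_a,X_a^*\}\rangle$. With
$[\beta_{k,j},\beta_{k,j}^*]\le1$ this gives
\begin{equation}\label{eq:unc}
\frac12\sum_j\lambda_j\langle\beta_{k,j}^*\beta_{k,j}+\beta_{-k,j}^*\beta_{-k,j}\rangle
+\frac x{2L^3}\langle\rho_k^*\rho_k\rangle\ge\frac14\|\mathsf M\|_1-\frac12\sum_j\lambda_j.
\end{equation}

The entries of $\mathsf M$ are computed from $[\rho_k,\rho_k^*]=0$,
$[\beta_{k,j},\beta_{-k,j'}]=0$ and, for $h+k\in L_k$,
\[
[c_h^*c_{h+k},\rho_k^*]=[c_h^*c_{h+k},c_{h+k}^*c_h]=1-\tc_h^*\tc_h-\tc_{h+k}^*\tc_{h+k}.
\]
The remaining commutators of pairs with the same $k$ vanish. Only modes with
$|e_r|\ge\sigma$ occur. So $\mathsf M$ differs from its value $\mathsf M_0$ in
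$\psi_\FS$ by at most $M^Ct/\sigma\le M^C\mu^3$ in trace norm. The matrix
$\mathsf M_0$ has diagonal $(\lambda_j,-\lambda_j,0)$. Its only other entries,
in the last row and column, are $\pm(x\lambda_jn_j')^{1/2}$, where
\[
n_j'=n_j(k)^{-1}\Big(\int_ha_j(h+k,h)\Big)^2\ge n_j(k).
\]
Its eigenvalues are therefore $0$ and $\pm\Omega_j$, with $\Omega_j\ge0$
determined by
\begin{equation}\label{eq:Omega}
\prod_j\frac{\omega^2+\Omega_j^2}{\omega^2+\lambda_j^2}
=1+x\sum_j\frac{2\lambda_jn_j'}{\omega^2+\lambda_j^2}.
\end{equation}
We take logarithms and integrate over $\omega>0$. With
$\nu'=\sum_jn_j'\delta_{\lambda_j}$ this yields
\begin{equation}\label{eq:trace}
\frac14\|\mathsf M_0\|_1-\frac12\sum_j\lambda_j=\frac12\sum_j(\Omega_j-\lambda_j)
=\fg(x,\nu')+\frac x2|\nu'|.
\end{equation}

By (b) the right side is increasing in $\nu'$. We may thus replace $n_j'$ by the
density of those $h$ with $a_j(h+k,h)=1$. The resulting measure arises from
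$\nu_k$ by removing some pairs and moving the others as in (c). The removed pairs
are of three kinds:
\begin{itemize}
\item Those with $|e_h|<2\sigma$ or $e_{h+k}<2\sigma$. Their mass is
$\tO(\sigma)$ by \eqref{eq:shell}.
\item Those with energy within $\gamma\kappa$ of an end of a bin. On average over
$y$ their mass is at most $2\gamma|\nu_k|\le C\sigma$.
\item The remaining ones in bins which are not good. Their mass is at most
$CM^6n_*=C\sigma$.
\end{itemize}
We now apply $\int_k$ to \eqref{eq:unc}, use \eqref{eq:kin2} and \eqref{eq:Wpos},
and average over $y$. This gives
\[
\cE(K)\ge\fr(V_K)-\tO(\alpha^2/M)-M^CK^3\mu^3.
\]
The last term is at most $M^C\alpha^3$, which is negligible for small $\epsilon$.
\epf

\section{The Upper Bound at the Screening Scale}\label{sec:upper}

In this section we prove the matching bound.

\begin{thm}\label{thm:upper}
If $\epsilon$ is small enough, then $\cE^\Lambda(K)\le\fr(V_K)+\tO(\alpha^2/M)$.
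\end{thm}

We first construct a state on a torus slightly larger than the screening length,
where there are only $M^C$ excitations. We then fill $\T_L$ with copies of it.

\subsection{The State in One Box}

Let $\ell_0/\mu\le R\le2M^{22}/\mu$. Let $\fk=\fk_+\oplus\fk_-$ be spanned by the
plane waves on $\T_R$ with $2\sigma\le\pm e_p\le3K$. Then
$\dim\fk\le M^C\mu^{-2}$. In this subsection we work in the Fock space over
$\fk$. The Fermi state has $\fk_-$ filled, and $T$ and $\rho_l$ are compressed to
$\fk$. We write $\nu_l^R$ for the measure $\nu_l$ on $\T_R$.

\begin{prop}\label{prop:box}
Let $\tilde V\ge0$ be even on $\Z_R$ with $R^{-3}\sum_l\tilde V(l)\le C\alpha K$.
Then there is a normalized $\Phi$, of total momentum zero, with equally many
particles and holes and at most $M^C$ of each, such that
\[
(1+\gamma)\langle T\rangle_\Phi+\frac1{2R^3}\sum_l\tilde V(l)\langle\no{\rho_l^*\rho_l}\rangle_\Phi
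\le\sum_{0<|l|\le K}\fg(\tilde V(l),\nu_l^R)+\tO(R^3\alpha^2/M).
\]
\end{prop}

\pf Note that $R^3\alpha^2\ge\ell_0^3\mu$, so errors of size $\mu/M$ or
$M^C\mu^2$ are allowed.

\textit{Step 1: The bosonic state.} For $0<|l|\le K$ let $S_{l,j}$ be the set of
$p\in L_l$ with $|e_p|,|e_{p-l}|\ge2\sigma$ and
$j\kappa\le\ve_{l,p}<(j+1)\kappa$. Keep the indices $i=(l,j)$ with
$|S_i|\ge n_*R^3$. There are at most $M^C$ of them. With bosonic operators $a_i$
and $\lambda_{l,j}=(1+\gamma)(j+1)\kappa$, let
\[
\mathbb H=\sum_i\lambda_ia_i^*a_i+\frac1{2R^3}\sum_l\tilde V(l)\no{Y_l^*Y_l},\qquad
Y_l=\sum_j|S_{l,j}|^{1/2}(a_{l,j}+a_{-l,j}^*).
\]
This is a system of harmonic oscillators. For each $l$ the frequencies are given
by \eqref{eq:Omega}, with $x=\tilde V(l)$ and $n_j'=|S_{l,j}|/R^3$. By
\eqref{eq:trace} the ground state energy is
$E_0=\sum_l\fg(\tilde V(l),\sum_jn_j'\delta_{\lambda_{l,j}})$. By (b), (c) and
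\eqref{eq:shell},
\[
E_0=\sum_{0<|l|\le K}\fg(\tilde V(l),\nu_l^R)+\tO(R^3\alpha^2/M).
\]
The ground state $\xi_0$ is Gaussian and has momentum zero. The boson number
$\cN_b$ obeys
\[
\mathbb H\ge\sigma\cN_b-M^C\mu,\qquad\pm\mathbb H\le M^C\mu(\cN_b+1).
\]
As $E_0\le0$ we get $\langle\cN_b\rangle_{\xi_0}\le M^C$, and then
$\langle\cN_b^2\rangle_{\xi_0}\le M^C$ by Wick's theorem. Write
$\xi_0=\xi_\le+\xi_>$ according to whether $\cN_b\le n$. Then
\[
\langle\xi_\le,(\mathbb H-E_0)\xi_\le\rangle=\langle\xi_>,(\mathbb H-E_0)\xi_>\rangle\le M^C\mu/n.
\]
For a suitable $n\le M^C$, the vector $\xi=\xi_\le/\|\xi_\le\|$ therefore has
energy at most $E_0+\mu/M$.

\textit{Step 2: From bosons to fermions.} For $A:\fk_-\to\fk_+$ write
$b^*(A)=\dG(A)$ and $b(A)=\dG(A^*)$. On vectors with at most $n$ pairs both have
norm at most $(n+1)^{1/2}\|A\|_\HS$, by the Cauchy--Schwarz inequality and
\eqref{eq:comm}. The operators
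\[
A_i=|S_i|^{-1/2}\sum_{p\in S_i}|p\rangle\langle p-l|
\]
are orthonormal in the Hilbert--Schmidt sense, and $\|A_i\|\le M^C\mu$. Define a
linear map $\Gamma$ by sending the bosonic vacuum to the Fermi state and
requiring $\Gamma a_i^*=b^*(A_i)\Gamma$. Since
$[[b(A),b^*(A_i)],b^*(A_{i'})]=-b^*(A_iA^*A_{i'}+A_{i'}A^*A_i)$, we have
\begin{equation}\label{eq:Gamma}
b(A)\Gamma=\Gamma a(A)-\sum_{i,i'}b^*(A_iA^*A_{i'})\,\Gamma a_ia_{i'},\qquad
a(A)=\sum_i\tr(A^*A_i)\,a_i.
\end{equation}
Here $\|A_iA^*A_{i'}\|_\HS\le M^C\mu\|A\|$.

Let $\Gamma_d$ be the restriction of $\Gamma$ to $d\le n$ bosons. Then
$\Gamma_d=d^{-1}\sum_ib^*(A_i)\Gamma_{d-1}a_i$, so \eqref{eq:Gamma} gives
\[
\Gamma_d^*\Gamma_d=d^{-1}\sum_ia_i^*\Gamma_{d-1}^*\Gamma_{d-1}a_i
+O\big(M^C\mu^2\|\Gamma_{d-1}\|\|\Gamma_{d-2}\|\big),
\]
with no error for $d=1$. We have $\|d^{-1}\sum_ia_i^*Xa_i\|\le\|X\|$ on this
sector. By induction $\|\Gamma_d^*\Gamma_d-1\|\le dM^C\mu^2$. The ranges of the
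$\Gamma_d$ are orthogonal. On $\{\cN_b\le n\}$ we have thus shown, for small
$\epsilon$,
\begin{equation}\label{eq:iso}
\|\Gamma^*\Gamma-1\|\le M^C\mu^2,\qquad\|b(A)\Gamma-\Gamma a(A)\|\le M^C\mu\|A\|.
\end{equation}

\textit{Step 3: The energy.} Take $\Phi=\Gamma\xi/\|\Gamma\xi\|$. We have
$T\Gamma=\sum_ib^*(A_i')\Gamma a_i$, where $A_i'=[-\Delta,A_i]$. Moreover
$\|A_i'\|\le CK\|A_i\|$ and $a(A_i')=\bar\ve_ia_i$, with $\bar\ve_i$ the mean of
$\ve_{l,p}$ over $S_i$. So \eqref{eq:iso} gives
\[
(1+\gamma)\langle T\rangle_\Phi\le\sum_i\lambda_i\langle a_i^*a_i\rangle_\xi+M^C\mu^3.
\]
Next write $\no{\rho_l}=b(X_l)+b^*(X_{-l})+D_l$, where $X_l$ is the part of
$e^{il\cdot x}$ mapping $\fk_-$ to $\fk_+$. We have $\|X_l\|\le1$,
$\|X_l\|_\HS\le M^C/\mu$ and $a(X_l)=\sum_j|S_{l,j}|^{1/2}a_{l,j}$. The operator
$D_l$ conserves the number of excitations and is bounded by it. The terms of
$\no{\rho_l^*\rho_l}$ containing $D_l$ are therefore $O(M^C/\mu)$, and
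\eqref{eq:iso} applies to the others. For every $l$ we get
\[
\langle\no{\rho_l^*\rho_l}\rangle_\Phi=\langle\no{Y_l^*Y_l}\rangle_\xi+O(M^C/\mu),
\]
where $Y_l=0$ if no index $(l,j)$ was kept. The total error is
$M^C\alpha K/\mu\le M^C\mu^2$. \epf

\subsection{Filling the Torus}

Let $\vartheta_0$ be smooth and non-decreasing, equal to $0$ on
$(-\infty,-\frac12]$ and to $\frac\pi2$ on $[\frac12,\infty)$. For $b\le R$ define
on $\R^3$
\begin{equation}\label{eq:window}
g_{R,b}(x)=\prod_{j=1}^3\sin\vartheta_0\Big(\frac{x_j+R/2}b\Big)\cos\vartheta_0\Big(\frac{x_j-R/2}b\Big).
\end{equation}
Its square is the convolution of the indicator of a cube of side $R$ with a
probability density. Hence the $R\Z^3$-translates of $g_{R,b}^2$ sum to $1$. The
function is supported in a cube of side $R+b$, and its derivatives of order $n$
are $O(b^{-n})$.

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:upper}:} Let $b=M^{11}/\mu$ and
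$R_0=M^{22}/\mu$. In \eqref{eq:Wick} we have $0\le\Sigma\le C\alpha K$. In a state
with $M^C\mu^3$ excitations per unit volume, that term is thus $O(M^C\alpha^3)$
per unit volume. If $L<R_0$, the theorem now follows from Proposition
\ref{prop:box} with $R=L$ and $\tilde V=\hat V_K$, the modes outside $\fk$ being
left as in $\psi_\FS$.

So let $L\ge R_0$. Put $R'=L/\lfloor L/R_0\rfloor$, $R=R'-b$ and $g=g_{R,b}$. Let
$x_n$ run through the points of $R'\Z^3$ in $\T_L$.

\textit{Step 1: Embedding the boxes.} Regard $f\in\fk$ as a periodic function on
$\R^3$ and put $J_nf=(gf)(\cdot-x_n)$. The $J_n$ are isometries with orthogonal
ranges. They combine to an isometry $J$ on $\bigoplus_n\fk$. We correct it so
that it respects particles and holes exactly.

Let $g'$ have Fourier transform $\hat g(k)(1-z(20|k|/\sigma))$. By Taylor's
formula near the support of $g$, and by the rapid decay of the mollifier away
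from it,
\[
|g(x)-g'(x)|\le C_d(b\sigma)^{-d}\langle|x|/R\rangle^{-4}\quad\text{for every }d.
\]
Define $J'$ as $J$, with $g'$ in place of $g$ and periodized over $L\Z^3$. The
Cauchy--Schwarz inequality over the boxes gives $\|J-J'\|\le C_d(b\sigma)^{-d}$.
Moreover $J'$ maps the copies of $\fk_\pm$ to functions with momenta in
$\sigma\le\pm e_p\le4K$. So does the isometry $\tilde J=J'(J'^*J')^{-1/2}$. Its
components $\tilde J_n$ are translates of one another. As $b\sigma=M^9$,
\begin{equation}\label{eq:JJ}
\|\tilde J-J\|\le C_dM^{-d}\quad\text{for every }d.
\end{equation}

Let $\tilde V$ be given by \eqref{eq:Vtilde} below, and $\Phi$ by Proposition
\ref{prop:box}. The trial state $\Psi$ is the product state which has a copy of
$\Phi$ in the range of each $\tilde J_n$, and no excitation in the orthogonal
complement. It has exactly $N$ particles and lies in $\cH^\Lambda$.

\textit{Step 2: The kinetic energy.} Let $\mathsf h=-\Delta-1$. On $\fk$ we have
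$\|\mathsf hJ_n-J_n\mathsf h\|\le C/b$, and also $\|\mathsf h\tilde J_n\|\le4K$.
With \eqref{eq:JJ} this gives
$\|\tilde J_n^*\mathsf h\tilde J_n-\mathsf h\|\le C/b\le\gamma\sigma$. Since
$|\mathsf h|\ge2\sigma$ on $\fk$, each box contributes at most
$(1+\gamma)\langle T\rangle_\Phi$.

\textit{Step 3: The interaction.} Let $O_k=e^{-ik\cdot x}$ and
$O_{k,n}=\tilde J_n^*O_k\tilde J_n$. Let $\delta_n$ be the change of the
one-particle density matrix due to box $n$. These operators have orthogonal
supports, $\|\delta_n\|\le1$ and $\|\delta_n\|_1\le M^C$. In a normal ordered
monomial with non-zero expectation, the four fields lie in one box or two in each
of two boxes. Hence
\[
\langle\no{\rho_k^*\rho_k}\rangle_\Psi=\sum_n\langle\no{\dG(O_{k,n})^*\dG(O_{k,n})}\rangle_\Phi
+\sum_{n\ne n'}\Big(\overline{\tr(O_k\delta_n)}\tr(O_k\delta_{n'})-\tr(O_k^*\delta_nO_k\delta_{n'})\Big).
\]
The second sum is at most $|\sum_n\tr(O_k\delta_n)|^2+2\sum_n\|\delta_n\|_1$. Here
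$\sum_n\tr(O_k\delta_n)$ vanishes unless $k\in\Z_{R'}$, and is at most
$M^C(L/R')^3$. The second sum thus contributes at most
$M^C\alpha KR'^{-3}\le M^C\alpha^3$ to $w(V_K)$.

The summand of the first sum is a quadratic form in $O_{k,n}$, bounded by
$M^C\dim\fk$ times the squared operator norm. Replacing $\tilde J_n$ by $J_n$
therefore changes $w(V_K)$ by at most $M^C\alpha^2\|\tilde J-J\|$, which is
negligible by \eqref{eq:JJ}. On $\fk$,
\[
J_n^*O_kJ_n=e^{-ik\cdot x_n}\sum_{l\in\Z_R}R^{-3}\widehat{g^2}(k-l)\,e^{-il\cdot x}.
\]
Products of terms with different $l$ have zero expectation, since $\Phi$ has a
definite momentum. Each box thus contributes
$\frac1{2R^3}\sum_l\tilde V(l)\langle\no{\rho_l^*\rho_l}\rangle_\Phi$, where
\begin{equation}\label{eq:Vtilde}
\tilde V(l)=\int_k\hat V_K(k)\,\Xi(k-l),\qquad\Xi=R^{-3}|\widehat{g^2}|^2.
\end{equation}
Parseval's identity on $\T_R$ gives $R^{-3}\sum_l\Xi(k-l)\le1$. So $\tilde V$
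satisfies the hypothesis of Proposition \ref{prop:box}, and we conclude that
\begin{equation}\label{eq:sofar}
\cE^\Lambda(K)\le R'^{-3}\sum_{l\in\Z_R,\,0<|l|\le K}\fg(\tilde V(l),\nu_l^R)+\tO(\alpha^2/M).
\end{equation}

\textit{Step 4: Comparing the two lattices.} By Parseval's identity on $\T_L$,
\[
\int_k\Xi(k-l)=R^{-3}\int g^4=1-O(b/R),\qquad\int_k\Xi(k-l)|k-l|^2\le Cb^{-2}.
\]
The function $V^\flat(k)=\hat V_K(k)z(8|k|/\sigma)\le\hat V_K(k)$ is bounded by
$CM^4$ and has Lipschitz constant at most $CM^6/\mu$. Hence
$\tilde V\ge V^\flat-CM^{-5}$. By (a) we may replace $\tilde V$ by $V^\flat$ in
\eqref{eq:sofar}, at the cost $CK^4M^{-5}=C\alpha^2/M$. We may also replace
$R'^{-3}$ by $R^{-3}$, at a cost $CM^2\alpha^2b/R$. Likewise, replacing
$\hat V_K$ by $V^\flat$ changes $\fr(V_K)$ by at most $C\alpha\sigma^2$.

On both tori we now give each pair the weight $z(e_p/\sigma)z(-e_h/\sigma)$. By
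(b) this costs $\tO(\alpha^2/M)$. For $|k|\le2K$ the function
\[
(h,k)\mapsto z(e_{h+k}/\sigma)\,z(-e_h/\sigma)\frac{2\ve}{\ve^2+\omega^2},\qquad\ve=e_{h+k}-e_h,
\]
is supported in $|e_h|\le CK$ and has gradient at most
$CK\sigma^{-1}(\sigma^2+\omega^2)^{-1}$. Replacing the sum over $h$ by an integral
therefore changes $\fg$ by at most $CM^4K^2\sigma^{-2}/R=CM^{10}/R$, on either
torus. The resulting function of $k$ is supported in $|k|\le K$ and has Lipschitz
constant at most $CM^{10}$. Its Riemann sums over $\Z_R$ and $\Z_L$ agree up to
$CK^3M^{10}/R\le C\alpha^2M^{-9}$. This proves the theorem. \epf

\subsubsection*{Conclusion of Theorem \ref{thm:main}}

Fix $\epsilon$ so small that Theorems \ref{thm:lower} and \ref{thm:upper} hold.
Then fix $\delta$ so small that $\Lambda^CM^{-1/2}\le\Lambda^{-1/2}$ in Theorem
\ref{thm:large}. The three theorems give
\[
|\cE(\infty)-\fr(V)-\fx(V,V)|\lesssim\alpha^2\Lambda^{-1/2}.
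\]
This is \eqref{eq:goal} with $c=\delta/3$, for both values of $m$. \epf

\section{The Thermodynamic Limit}\label{sec:TL}

In this section we prove Theorem \ref{thm:GB}, first on the torus and then in
$\R^3$.

\subsection{Evaluation of the Constants}

Fix $\alpha$ and let $L\to\infty$. Then
$L^{-3}E_\FS\to\frac q{10\pi^2}-\frac{q\alpha}{32\pi^4}$, the usual kinetic and
exchange energies. The sums $\fr(V)$ and $\fx(V,V)$ converge to the corresponding
integrals $\fr_\infty$ and $\fx_\infty$. Indeed, by \eqref{eq:lune} and
\eqref{eq:xbound}, very small and very large momentum transfers contribute little,
uniformly in $L$. For the other transfers, the same is true of pairs very close to
the Fermi surface, by (b) and \eqref{eq:lune}. What remains are Riemann sums of
bounded, almost everywhere continuous functions on bounded sets.

The integral $\fx_\infty$ is the second order exchange energy of \cite{GB}.
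Onsager, Mittag and Stephen \cite{OMS} evaluated it as
$\frac{\log2}3-\frac{3\zeta(3)}{2\pi^2}$ Rydberg per particle. In our units this
says $\fx_\infty=c_{\mathrm{ex}}\alpha^2$.

In $\Pi$ we may sum over all $h=p-k\in B_F$, since the added terms cancel under
$h\mapsto-h-k$. So $\Pi(k,2|k|y)\to\chi(|k|,y)$ as in \eqref{eq:chi}, and
\[
\fr_\infty=\frac1{2\pi^3}\int_0^\infty\!\!\int_0^\infty k^3F\big(\alpha\chi(k,y)/k^2\big)\,dk\,dy.
\]
The integral in \eqref{eq:chi}, as a function of $a=k/2$, vanishes at $0$ and has
derivative $2\int_{a-1}^{a+1}\frac{x(x-a)}{x^2+y^2}dx$. It follows that for $k\le1$
\[
|\chi(k,y)-\chi_0(y)|\le Ck\langle y\rangle^{-2},\qquad\chi_0(y)\le C\langle y\rangle^{-2}.
\]
Write $F(x)=-x^2/2+F_3(x)$, so that $0\le F_3'(x)\le\min\{x,x^2\}$. The
contribution of $F_3$ from $k>1$ is $O(\alpha^3)$. For $k\le1$, replacing $\chi$
by $\chi_0$ in $F_3$ costs at most
\[
C\int_0^1\alpha k^2\min\{\alpha k^{-2},\alpha^2k^{-4}\}\,dk\le C\alpha^{5/2}.
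\]
Finally
$\int_0^1k^3F(x/k^2)dk=\frac{x^2}4(\log x-\frac12)+O(x^3)$, and
$\int_0^\infty(1-y\arctan\frac1y)^2dy=\frac\pi3(1-\log2)$. Altogether
\[
\fr_\infty=\frac{q^2(1-\log2)}{384\pi^6}\alpha^2\log\alpha+c_{\mathrm{bos}}\alpha^2+O(\alpha^{5/2}).
\]
With Theorem \ref{thm:main} this proves Theorem \ref{thm:GB} on the torus.

\subsection{Jellium and the Uniform Electron Gas}

Let $e_*$ denote the expansion in Theorem \ref{thm:GB} without its error term.
Split $V=V^<+V^>$, where $V^<$ consists of the scales $s\le\alpha^2$. Split
$V_{\mathrm C}=V_{\mathrm C}^<+V_{\mathrm C}^>$ on $\R^3$ in the same way. Removing
$V^<$ changes $E_\FS$ by $O(\alpha^3L^3)$. So by \eqref{eq:goal} with $m=\alpha^2$,
the ground state energy $E^>_L$ on $\T_L$ with the potential $V^>$ satisfies
\begin{equation}\label{eq:IR}
\liminf_{L\to\infty}L^{-3}E_L^>\ge e_*-C\alpha^{2+c}.
\end{equation}

\begin{prop}
It holds that $e_{\mathrm{Jel}}\ge e_*-C\alpha^{2+c}$.
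\end{prop}

\pf Consider jellium at a density $\varrho'>\varrho$, with $N=|B_F|$ electrons in
a cube of volume $N/\varrho'$. For large $L$ this cube fits into $\T_L$, leaving
a gap of order $L$.

The function $V_{\mathrm C}^<$ is of positive type, so its total contribution is at
least $-\frac N2V_{\mathrm C}^<(0)\ge-C\alpha^3N$. The function $V_{\mathrm C}^>$
is non-negative and rapidly decaying at infinity. Let $I$ be its integral. The
attraction to the background contributes at least $-N\varrho'I$, and the
self-energy of the background is $\frac12N\varrho'I+o(N)$. In the repulsion we may
replace $V_{\mathrm C}^>$ by its periodization $V^>+I/L^3$, with a total error
$o(1)$. The jellium energy is therefore at least
\[
E_L^>-\tfrac12NI(\varrho'-N/L^3)-C\alpha^3N-o(N).
\]
Let $L\to\infty$ and use \eqref{eq:IR}. Then let $\varrho'\downarrow\varrho$. \epf

\begin{prop}
It holds that $e_{\mathrm{UEG}}\le e_*+C\alpha^{2+c}$.
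\end{prop}

\pf Let $\Psi$ be a ground state of $H_N$ with definite momentum, and put
$S_k=\langle\rho_k^*\rho_k\rangle$. The two cases of \eqref{eq:goal} and the
variational principle give $w(V^<)\le C\alpha^{2+c}$. Theorem \ref{thm:apriori}
gives $w(V_s)\le C$ for $s\ge1$, where now $m=0$. There is a constant $c_0>0$ such
that $\hat V_s\ge\hat V/2$ for $0<|k|\le c_0s$. So by \eqref{eq:Wpos}, and by
summing over dyadic $s$ for the second bound,
\begin{equation}\label{eq:Sk}
L^{-3}\int_{0<|k|\le c_0\alpha^2}\hat VS_k\le C\alpha^{2+c},\qquad
L^{-3}\int_{|k|>c_0\alpha^2}|k|^{-2}\hat V\,(S_k+N)\le C(\alpha),
\end{equation}
uniformly in $L$.

Fix a small $\eta>0$ and let $g=g_{L,\eta L}$ be as in \eqref{eq:window}. Extend
$\Psi$ periodically. Then $\Psi_g=\prod_ig(x_i)\Psi$ is a normalized state on
$\R^3$ with density $Ng^2/L^3$. Its kinetic energy exceeds that of $\Psi$ by
$NL^{-3}\int|\nabla g|^2=o(L^3)$. Its interaction energy minus the direct term is
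\begin{equation}\label{eq:ind}
\frac12\int_{k\ne0}\tilde V(k)(S_k-N)-\frac N{2L^3}\tilde V(0),\qquad
\tilde V(k)=\int_{\R^3}\frac{\alpha\,P(\xi)}{|k-\xi/L|^2}\,d\xi,
\end{equation}
where $P=(2\pi)^{-3}|\widehat{g_{1,\eta}^2}|^2$. The interaction energy of $\Psi$
on the torus is $\frac12\int_{k\ne0}\hat V(S_k-N)=O(L^3)$.

The function $P$ is even and Schwartz, with integral $P_0=1-O(\eta)$. So
$\tilde V(0)\le C_\eta L^2$, and Taylor's formula gives
\begin{equation}\label{eq:V1}
|\tilde V(k)-P_0\hat V(k)|\le C_\eta(L|k|)^{-2}\hat V(k)\qquad(k\ne0).
\end{equation}
We also have, uniformly in $\eta$,
\begin{equation}\label{eq:V2}
\tilde V(k)\le C\hat V(k).
\end{equation}
Indeed, $P(\xi)\le C\prod_j\langle\xi_j\rangle^{-2}$ by the convolution structure
of $g^2$. The region $|\xi|\le L|k|/2$ contributes at most $4\hat V(k)$. Elsewhere
$\langle\xi_j\rangle^{-2}\le C(L|k|)^{-2}$ for some $j$. Integrating
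$|Lk-\xi|^{-2}$ over this $\xi_j$ leaves a locally integrable singularity in the
other two variables, and \eqref{eq:V2} follows.

In \eqref{eq:ind} we use \eqref{eq:V2} for $|k|\le c_0\alpha^2$ and \eqref{eq:V1}
for the other $k$. By \eqref{eq:Sk}, the expression \eqref{eq:ind} exceeds the
interaction energy of $\Psi$ by at most $CL^3(\alpha^{2+c}+\eta)+o(L^3)$. Let
$L\to\infty$, with $\eta\to0$ sufficiently slowly. After a dilation by a factor
tending to $1$, which makes the interior density exactly $\varrho$, the states
$\Psi_g$ are admissible for $e_{\mathrm{UEG}}$. The claim now follows from Theorem
\ref{thm:GB} on the torus. \epf

\subsubsection*{Conclusion of Theorem \ref{thm:GB}}

By the last two propositions and the identity $e_{\mathrm{Jel}}=e_{\mathrm{UEG}}$
of \cite{Cs}, both energies equal $e_*+O(\alpha^{2+c})$. \epf

\begin{thebibliography}{99}
\small
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta, B. Schlein, Upper bound on the
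correlation energy of a dense Fermi gas in the thermodynamic limit,
arXiv:2610.25262.
\bibitem{BNPSS1} N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer,
Optimal upper bound for the correlation energy of a Fermi gas in the mean-field
regime, Commun. Math. Phys. 374 (2020).
\bibitem{BNPSS2} N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer,
Correlation energy of a weakly interacting Fermi gas, Invent. Math. 225 (2021).
\bibitem{BPSS} N. Benedikter, M. Porta, B. Schlein, R. Seiringer, Correlation
energy of a weakly interacting Fermi gas with large interaction potential, Arch.
Ration. Mech. Anal. 247 (2023).
\bibitem{BP} D. Bohm, D. Pines, A collective description of electron interactions:
III, Phys. Rev. 92 (1953).
\bibitem{CM} W. J. Carr, A. A. Maradudin, Ground-state energy of a high-density
electron gas, Phys. Rev. 133 (1964).
\bibitem{CHN1} M. R. Christiansen, C. Hainzl, P. T. Nam, The random phase
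approximation for interacting Fermi gases in the mean-field regime, Forum Math. Pi
11 (2023).
\bibitem{CHN2} M. R. Christiansen, C. Hainzl, P. T. Nam, The Gell-Mann--Brueckner
formula for the correlation energy of the electron gas: a rigorous upper bound in
the mean-field regime, Commun. Math. Phys. 401 (2023), arXiv:2208.01581.
\bibitem{CHN3} M. R. Christiansen, C. Hainzl, P. T. Nam, The correlation energy of
the electron gas in the mean-field regime, arXiv:2405.01386.
\bibitem{Cs} M. A. Csirik, Equality of the jellium and the uniform electron gas
energies, arXiv:2610.20910.
\bibitem{FGHP} M. Falconi, E. L. Giacomelli, C. Hainzl, M. Porta, The dilute Fermi
gas via Bogoliubov theory, Ann. Henri Poincar\'e 22 (2021).
\bibitem{FL} C. Fefferman, R. de la Llave, Relativistic stability of matter I, Rev.
Mat. Iberoam. 2 (1986).
\bibitem{FRS} S. Fournais, B. Ruba, J. P. Solovej, Ground state energy of dense
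gases of strongly interacting fermions, arXiv:2402.08490.
\bibitem{GB} M. Gell-Mann, K. A. Brueckner, Correlation energy of an electron gas
at high density, Phys. Rev. 106 (1957).
\bibitem{GS} G. M. Graf, J. P. Solovej, A correlation estimate with applications to
quantum systems with Coulomb interactions, Rev. Math. Phys. 6 (1994).
\bibitem{HPR} C. Hainzl, M. Porta, F. Rexze, On the correlation energy of
interacting fermionic systems in the mean-field regime, Commun. Math. Phys. 374
(2020).
\bibitem{Has} M. B. Hastings, Perturbation theory and the sum of squares,
arXiv:2205.12325.
\bibitem{LLS} M. Lewin, E. H. Lieb, R. Seiringer, Statistical mechanics of the
uniform electron gas, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{LN} E. H. Lieb, H. Narnhofer, The thermodynamic limit for jellium, J.
Stat. Phys. 12 (1975).
\bibitem{Macke} W. Macke, \"Uber die Wechselwirkungen im Fermi-Gas, Z. Naturforsch.
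5a (1950).
\bibitem{OMS} L. Onsager, L. Mittag, M. J. Stephen, Integrals in the theory of
electron correlations, Ann. Phys. (Leipzig) 18 (1966).
\bibitem{Rob} D. W. Robinson, The Thermodynamic Pressure in Quantum Statistical
Mechanics, Lecture Notes in Physics 9, Springer (1971).
\bibitem{SBFB} K. Sawada, K. A. Brueckner, N. Fukuda, R. Brout, Correlation energy
of an electron gas at high density: plasma oscillations, Phys. Rev. 108 (1957).
\end{thebibliography}

\end{document}
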